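\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{xrem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}

\title{Partially Thermostated Newtonian Systems:\\ Equilibrium in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ particles moving by Newton's equations, of which $m$, possibly only one, are in contact with a Maxwellian thermostat. There is no other randomness. We obtain relaxation times that are polynomial in $N$ in two settings. i) For a gas with a potential of Lennard-Jones type, at any fixed density and temperature, bounded observables relax as fast as under heat-bath Monte Carlo on all $N$ particles, up to polynomial losses. For a dilute repulsive gas this gives relaxation of the full $N$-particle law in polynomial time from polynomially bounded initial densities, and a single particle can carry the gas from one temperature to another in polynomial time. ii) The two-dimensional mean-field Coulomb plasma, at any temperature, converges in total variation from every initial law of finite relative entropy, in a time polynomial in $N$ and in that entropy. The optimal exponents remain open.
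\end{abstract}

\section{Introduction}

How does the time that a gas needs to reach equilibrium depend on its number $N$ of particles? Kac \cite{Kac} made this question tractable by replacing Newton's equations with random binary collisions. The spectral gap of his model is bounded below uniformly in $N$ \cite{Jan,CCL}, and there are relaxation estimates uniform in $N$ for more realistic random collisions \cite{MM}. Bonetto, Loss and Vaidyanathan \cite{BLV} coupled the model to a heat bath. Tossounian and Vaidyanathan \cite{TV} coupled only $m$ of the particles, so that the others can learn the temperature only through the interaction. They found a gap of order $m/N$ and an entropy decay rate of order at least $m/N^2$. Thus one thermostated particle equilibrates the Kac gas in polynomial time. In that model, however, every collision supplies fresh randomness.

Much less is known when the interaction is Hamiltonian. If noise acts on every particle, there are rates with explicit dependence on $N$, both for the Maxwellian (Andersen) thermostat \cite{And,BRE} and for Langevin dynamics with singular potentials \cite{BGH,CHSG}. If noise acts on a few particles, convergence at fixed $N$ is known for oscillator networks \cite{EPR,CEHR} and for linear systems with one particle exposed to external collisions \cite{LM}. The closest work is that of Mertz, Nersesyan and Rissel \cite{MNR}. They show that a system with singular interactions can be controlled through a single particle, by pushing it towards each of the others, and they apply this to exponential mixing. Relaxation times polynomial in $N$ with such degenerate noise are known for harmonic chains and weak perturbations of them \cite{Men,BM,Lu}. We know of no such bound for a gas. The usual passage from controllability to mixing goes through a minorization on a small ball of phase space, which costs a factor at least exponential in $N$.

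In this paper we keep the thermostat of \cite{TV}, put Newton's equations in place of the Kac collisions, and prove polynomial bounds. No kinetic limit is taken, and nothing is assumed about ergodicity of the Hamiltonian flow. The main step is a comparison inequality. It says that the dissipation caused by one thermostat in unit time controls, with polynomial loss, the effect of redrawing both the position and the velocity of any other particle.

The geometric mechanism, a visit to each particle within reach of its singular core, is the one used in \cite{MNR}. We also use several classical devices: commutators of flows \cite{Hor}, overlap of transition kernels \cite{LS}, comparison of Dirichlet forms along paths \cite{DSC}, the link between observability and damping \cite{Har}, weak Poincar\'e inequalities \cite{RW}, and a particle version of the interaction Morawetz estimate \cite{CKSTT}.

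\section*{Description of Model and Results}

The particles move in a flat cubic torus $\Lambda$ of dimension $d\ge2$. We write $z=(x,v)$ and $z_j=(x_j,v_j)$. The phase space $\Omega$ consists of the points of $\Lambda^N\times\RR^{dN}$ with distinct positions, and
\[
H(z)=\tfrac12|v|^2+U(x),\qquad U(x)=\sum_{i<j}\phi(x_i-x_j).
\]
We treat two interactions.

\emph{The gas.} The volume is $|\Lambda|=N/\rho$ for a fixed density $\rho>0$. The function $\phi$ is the periodization of an even potential $V\in C^\infty(\RR^d\setminus\{0\})$ of finite range such that, for some $s>d$ and every $k\ge0$,
\[
\nabla^k\bigl(V(x)-|x|^{-s}\bigr)=o(|x|^{-s-k})\qquad\text{as }x\to0.
\]
The smoothly truncated Lennard-Jones potential in $d=3$ is an example.

\emph{The plasma.} Here $d=2$, $\Lambda$ is the unit torus, and $\phi=G/N$, where $-\Delta G=2\pi(\delta_0-1)$ and $\int G=0$. The function $G$ is bounded below, has nonnegative Fourier coefficients, and differs from $-\log|x|$ by a smooth function near $0$.

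In both cases the Hamiltonian flow $\Phi_t$ is defined on $\Omega$ for all times. It preserves volume and the Gibbs measure $\gamma=Z(\beta)^{-1}e^{-\beta H}dz$. Each of the particles $1,\dots,m$ carries a Poisson clock of rate $\mu>0$. When the clock rings, the particle keeps its position and receives a new Maxwellian velocity at inverse temperature $\beta$. Densities relative to $\gamma$ evolve by
\begin{equation}\label{E:master}
\frac{\partial h_t}{\partial t}=-\bigl(v\cdot\nabla_x-\nabla U\cdot\nabla_v\bigr)h_t-\T h_t,\qquad \T=\mu\sum_{k=1}^m(I-P_k),
\end{equation}
where $P_k$ is the Maxwellian average over $v_k$. This evolution preserves means and is a contraction on every $L^q(\gamma)$. We write $\|\cdot\|$ for the norm of $L^2(\gamma)$. Everything below holds for all $1\le m\le N$, and the case of interest is $m=1$.

Our first measure of the approach to equilibrium is
\[
\Theta(t)=\sup\Bigl\{\|h_t\|:\ \|h_0\|_\infty\le1,\ \int h_0\,d\gamma=0\Bigr\}.
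\]
In the stationary process, $\Theta(t)$ bounds the covariance of any two events separated by a time $t$, however many particles they involve.

Let $E_j$ be the conditional expectation under $\gamma$ given all particles other than $j$. The heat-bath Monte Carlo dynamics, which redraws every particle at rate one, has Dirichlet form and spectral gap
\[
\E(h)=\sum_{j=1}^N\|(I-E_j)h\|^2,\qquad \Gamma_N=\inf\Bigl\{\E(h):\ \|h\|=1,\ \int h\,d\gamma=0\Bigr\}.
\]
These depend only on the Gibbs measure. For the gas, Theorem \ref{T:gas} gives an exponent $\alpha>0$, depending only on $d$ and $s$, such that
\[
\Theta(t)^2\le 2\,\Gamma_N^{-1}t^{-\alpha}\qquad\text{for }t\ge N^{1/\alpha}.
\]
Moreover, $\Gamma_N$ is bounded below uniformly in $N$ when
\begin{equation}\label{E:dilute}
V\ge0\quad\text{and}\quad\rho\, b_\beta<\tfrac12,\qquad\text{where } b_\beta=\int_{\RR^d}(1-e^{-\beta V})\,dx .
\end{equation}
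For the plasma, Theorem \ref{T:plasma} gives, at every temperature, an $\alpha>0$ such that
\[
\Theta(t)\le e^{-t^\alpha}\qquad\text{for }t\ge N^{1/\alpha}.
\]
In both models, relaxation takes at least a time of order $N/m$ (Proposition \ref{P:lower}).

Our second measure is the relative entropy $S(f)=\int f\log f\,d\gamma$ of a probability density $f$. Theorem \ref{T:entropy} bounds $S(f_t)$ in terms of $\Theta(t)$. For the plasma it also gives, for every initial density,
\[
\|f_t-1\|_1\le5\,(1+S(f_0))\,t^{-\alpha}\qquad\text{for }t\ge N^{1/\alpha}.
\]
For the gas, Theorem \ref{T:cool} shows that a macroscopic change of temperature can be carried out through one particle in polynomial time, with small error in total variation.

\begin{xrem}
Constants $c,C,N_0$ depend only on $d,V,\rho,\beta,\mu$, and can be chosen uniformly for $\beta$ in a compact subset of $(0,\infty)$. We always assume $N\ge N_0$.
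\end{xrem}

Section \ref{S:comp} proves the comparison inequality. Sections \ref{S:L2} and \ref{S:ent} deduce convergence in $L^2$ and in entropy. The bounds on $\Gamma_N$ are proved in the Appendix.

\section{From One Thermostat to All Particles}\label{S:comp}

Fix a real parameter $M\ge N$. The letter $p$ denotes an exponent, independent of $M,N,m$, that may increase from line to line. For the gas it depends only on $d$ and $s$; other constants are absorbed in a factor $M$ by enlarging $N_0$. Vectors and derivatives are measured in the Euclidean and the associated operator norms.

We use two lengths $\ell<r$:
\[
\beta(4r)^{-s}=8\log M,\quad \ell=\theta r\quad\text{(gas)},\qquad\qquad r=M^{-9},\quad\ell=M^{-10}\quad\text{(plasma)}.
\]
The number $\theta=\theta(d,s)\le1/10$ is fixed in Lemma \ref{L:geom}. Define
\begin{align*}
\G&=\{z:\ |x_i-x_k|\ge4r\text{ for all }i\ne k,\ \ |v_i|\le M\text{ for all }i\},\\
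\G^+&=\{z:\ |x_i-x_k|\ge r\text{ for all }i\ne k,\ \ |v_i|\le 2M\text{ for all }i\},
\end{align*}
and
\[
\D(h)=\int_0^1\|(I-P_1)(h\circ\Phi_{-t})\|^2\,dt .
\]
Let $\bz$ have law $\gamma$, and obtain $\bz^j$ by redrawing particle $j$ from its conditional law. The pair $(\bz,\bz^j)$ is exchangeable, and $\|(I-E_j)h\|^2=\frac12\EE|h(\bz)-h(\bz^j)|^2$.

\begin{prop}\label{P:comp}
For every bounded Borel function $h$ and every $j$,
\[
\EE\bigl[\,|h(\bz)-h(\bz^j)|^2;\ \bz\in\G,\ \bz^j\in\G\,\bigr]\le M^p\,\D(h).
\]
\end{prop}

The idea is as follows. If $\D(h)$ is small, then $h$ hardly changes when we run the flow forward, kick particle $1$, and run the flow backward. With very short runs, a polynomial number of these operations takes particle $1$ on a tour of the system while the others stay almost frozen. Extra kicks at the stops of the tour then displace the endpoint in all $2dN$ directions. Two nearby starting points therefore lead to overlapping distributions of endpoints, so $h$ takes nearly the same value at both. This overlap is of order one, and no volume of a ball in $\RR^{2dN}$ enters the estimate. The next three lemmas carry this out.

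Put $U_j=\sum_{i\ne j}\phi(x_j-x_i)$. Call $x$ \emph{$j$-admissible} if the particles other than $j$ are at mutual distances at least $r/2$, and at distance at least $\ell/2$ from $x_j$.

\begin{lem}\label{L:geom}\
\begin{itemize}
\item[(a)] If $x$ is $j$-admissible, then $\beta|U_j(x)|\le p\log M$.
\item[(b)] For $2\le j\le N$, let $x^{(j)}$ be $1$-admissible with $|x^{(j)}_1-x^{(j)}_j|\le2\ell$. The matrix $B$ with blocks $B_{ij}=\nabla^2\phi(x_1^{(j)}-x_i^{(j)})$, $2\le i,j\le N$, is invertible and $\|B^{-1}\|\le M$.
\item[(c)] Consider finitely many disjoint closed balls in $\Lambda$ of radius at most $2r$. Any two points outside their interiors are joined by a path of length at most $M$ that avoids the interiors.
\end{itemize}
\end{lem}

\begin{proof}
For the gas, $|\nabla^kV(x)|\le C_{d,s}|x|^{-s-k}+C$ for $k\le2$. Among points at mutual distances at least $r/2$, at most $Cr^{-d}=o(r^{-s})$ are within the range of $V$ from a given point. Since $s>d$, summing over shells gives $|U_j|\le C_{d,s}\ell^{-s}$. For the plasma, $|U_j|\le C\log(1/\ell)$. This proves (a).

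In (b), all particles $i\ne1,j$ are at distance at least $r/4$ from $x_1^{(j)}$. For the gas this gives $\sum_{i\ne j}\|B_{ij}\|\le C_{d,s}r^{-s-2}$. The Hessian of $|x|^{-s}$ has eigenvalues $s(s+1)|x|^{-s-2}$ and $-s|x|^{-s-2}$, so the least singular value of $B_{jj}$ is at least $\frac s2(2\ell)^{-s-2}$. Fix $\theta$ so that this is at least twice the preceding bound. For the plasma the two bounds are $Cr^{-2}$ and $\ell^{-2}/(8N)\ge Mr^{-2}/8$. In both cases $\sum_i|(B\xi)_i|\ge\sum_j|\xi_j|$, whence $\|B^{-1}\|\le\sqrt N$.

For (c), take a shortest segment and replace each chord through a ball by a shortest arc on its boundary, which is possible because $d\ge2$. The length is at most $\frac\pi2\operatorname{diam}\Lambda\le M$.
\end{proof}

For $a\in\RR^d$ put $\hat a=(a,0,\dots,0)\in\RR^{dN}$, and define
\[
T_{t,a}z=\Phi_{-t}\bigl(\Phi_tz+(0,\hat a)\bigr),\qquad g_t=\bigl[(I-P_1)(h\circ\Phi_{-t})\bigr]\circ\Phi_t .
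\]
Each $T_{t,a}$ is a volume-preserving diffeomorphism of $\Omega$, and $T_{t,0}$ is the identity. Since $P_1(h\circ\Phi_{-t})$ does not depend on $v_1$, the function $h-g_t$ is invariant under $T_{t,a}$. Thus
\begin{equation}\label{E:move}
h\circ T_{t,a}-h=g_t\circ T_{t,a}-g_t,\qquad \int_0^1\|g_t\|^2dt=\D(h).
\end{equation}
Let $\mathcal A$ be the set of $z$ for which $x$ is $1$-admissible and all $|v_i|\le3M$. We write $U''$ for the Hessian of $U$.

\begin{lem}\label{L:kick}
There is an exponent $p_0$ such that, for $z\in\mathcal A$, $|a|\le1$ and $0\le t\le M^{-p_0}$,
\begin{equation}\label{E:taylor}
T_{t,a}z=z+(-t\hat a,\hat a)+R_t(a,z),
\end{equation}
where $R_t$ and its first two derivatives in $(a,z)$ are bounded by $M^pt^2$. Moreover,
\[
Y_t(z):=\partial_aT_{t,a}z\big|_{a=0}=\sum_{l=0}^3\frac{t^l}{l!}Y^l(z)+O(M^pt^4),
\]
where
\[
Y^0a=(0,\hat a),\quad Y^1a=(-\hat a,0),\quad Y^2a=(0,-U''\hat a),\quad Y^3a=\bigl(U''\hat a,-(v\cdot\nabla U'')\hat a\bigr).
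\]
\end{lem}

\begin{proof}
Where all distances are at least $\ell/4$ and all speeds at most $4M$, the Hamiltonian vector field and its derivatives up to order five are bounded by $M^p$. For $p_0$ large, both pieces of trajectory in the definition of $T_{t,a}z$ stay in this region. The variational equations and Gronwall's inequality then bound the derivatives of $(t,a,z)\mapsto T_{t,a}z$ up to order five by $M^p$. At $t=0$ we have $T_{0,a}z=z+(0,\hat a)$ and $\partial_tT_{t,a}z=(-\hat a,0)$, so \eqref{E:taylor} is Taylor's formula.

Next, $Y_ta=J_t(0,\hat a)$, where $J_t=(D\Phi_t(z))^{-1}$. For time-dependent vectors $\xi,\eta$, the variational equation gives
\[
\frac{d}{dt}\bigl[J_t(\xi,\eta)\bigr]=J_t\bigl(\dot\xi-\eta,\ \dot\eta+U''(x(t))\,\xi\bigr).
\]
Applying this three times gives $Y^1,Y^2,Y^3$.
\end{proof}

\begin{lem}\label{L:shift}
There is an exponent $p_1$ such that, for all $w\in\RR^{2dN}$ with $|w|\le M^{-p_1}$,
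\[
\int_{\G^+}|h(z+w)-h(z)|^2\,d\gamma(z)\le M^p\,\D(h).
\]
\end{lem}

\begin{proof}
Let $\eps=M^{-A}$. Until the last line of the proof, no exponent $p$ depends on $A$. We take $A$ so large that each of the finitely many errors of the form $\eps M^p$ below is smaller than the fixed negative powers of $M$ with which it is compared. We will have $p_1=10A$.

By \eqref{E:move} there are times $t_k\in[2k\eps,(2k+1)\eps]$, $0\le k\le3$, with $\|g_{t_k}\|^2\le\D(h)/\eps$. The Vandermonde matrix of the numbers $t_k/\eps$ has a uniformly bounded inverse. Hence there are numbers $c_{lk}$ with $|c_{lk}|\le C\eps^{-l}$ such that, on $\mathcal A$,
\begin{equation}\label{E:vander}
\sum_{k=0}^3c_{lk}Y_{t_k}=Y^l+O(\eps M^p),\qquad 0\le l\le3 .
\end{equation}

\emph{Step 1: the tour.} Partition $\Lambda^N$ by a grid of cubes $Q=Q_1\times\dots\times Q_N$ of side $\eta\in[\ell/(2M),\ell/M]$. Fix a cube containing a configuration $q$ with all distances at least $r$, and let
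\[
\mathcal B_Q=\{z:\ x\in Q,\ |v_i|\le2M+1\text{ for all }i\}\subset\mathcal A .
\]
Choose points $y_j$ with $|y_j-q_j|=\ell$. By Lemma \ref{L:geom}(c), some path of length at most $M^2$ starts at $q_1$, visits $y_2,\dots,y_N$ in turn, and stays at distance at least $\ell$ from $q_2,\dots,q_N$. Divide it into steps with displacements $(t_1-t_0)a$, where $|a|\le1/M$ and the $y_j$ are among the division points.

For each step apply $T_{t_1,-a}$ and then $T_{t_0,a}$. Apart from the remainders in \eqref{E:taylor}, this pair translates $x_1$ by $(t_1-t_0)a$ and changes nothing else. On arrival at $y_j$, insert the four maps $T_{t_k,\sigma_{jk}}$, $0\le k\le3$. The parameter $\sigma=(\sigma_{jk})$ ranges over the ball $|\sigma|\le\eps^4$ in $\RR^n$, $n=4d(N-1)$. In total this requires $K\le3M^3/\eps$ maps.

Let $\Psi_i(z,\sigma)$ be the composition of the first $i$ maps, and let $\Psi=\Psi_K$. Let $\Psi_i^0$ be the same composition with the remainders dropped. It adds to $z$ a vector that involves only particle $1$, is affine in $\sigma$, and has $\sigma$-derivative of norm at most $8N$. We claim that, for $z\in\mathcal B_Q$ and $|\sigma|\le\eps^4$,
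\begin{equation}\label{E:close}
\Psi_i(z,\sigma)\in\mathcal A,\qquad \|\Psi_i-\Psi_i^0\|_{C^2}\le\eps M^p .
\end{equation}
Indeed, $\Psi_i-\Psi_i^0$ is a sum of $i$ remainders, evaluated at $\Psi_0,\dots,\Psi_{i-1}$. Suppose that these earlier maps take values in $\mathcal A$ and are within $1$ in $C^2$ of their affine counterparts. The chain rule bounds the $C^2$ norm of the sum by $CKN^2M^p\eps^2\le\eps M^p\le1$, with an exponent independent of $i$. Therefore $\Psi_i$ puts particle $1$ within $\ell/8$ of the path and each other particle $j$ within $\ell/8$ of $q_j$, and all speeds are at most $3M$. This closes the induction.

The map $\Psi_i^0$ changes $v_1$ by at most $2/M$, and hence the kinetic energy by at most $C$. It changes the potential energy only through $U_1$. Lemma \ref{L:geom}(a) and \eqref{E:close} give
\begin{equation}\label{E:weight}
e^{-\beta H(z)}\le M^pe^{-\beta H(\Psi_i(z,\sigma))}.
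\end{equation}

\emph{Step 2: the parameters move the endpoint in every direction.} Let $z^{(j)}$ be the state on arrival at $y_j$ when $\sigma=0$. The inserted maps are then the identity, so
\[
\partial_{\sigma_{jk}}\Psi(z,0)=F_j\,Y_{t_k}(z^{(j)}),
\]
where $F_j$ is the derivative of the rest of the composition. This matrix does not depend on $k$. It equals $D_z\Psi\,(D_z\Psi_i)^{-1}$ for a suitable $i$, so $F_j=I+O(\eps M^p)$.

For $a,a'\in\RR^d$ and $\xi,\xi'\in\RR^{d(N-1)}$, set
\[
\Sigma(a,a',\xi,\xi')_{jk}=\mathbf 1_{j=2}\,(c_{0k}a+c_{1k}a')+c_{2k}\xi_j+c_{3k}\xi_j' .
\]
This is a linear map from $\RR^{2dN}$ to $\RR^n$ of norm at most $C\eps^{-3}$. By \eqref{E:vander}, at $\sigma=0$,
\begin{equation}\label{E:onto}
D_\sigma\Psi\;\Sigma=\Xi+O(\eps M^p),
\end{equation}
where
\[
\Xi(a,a',\xi,\xi')=Y^0a+Y^1a'+\sum_{j=2}^N\bigl(Y^2(z^{(j)})\xi_j+Y^3(z^{(j)})\xi'_j\bigr).
\]
The bound on second derivatives in \eqref{E:close} extends \eqref{E:onto} to all $|\sigma|\le\eps^4$.

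For $i\ge2$ we have $(U''\hat a)_i=-\nabla^2\phi(x_1-x_i)a$, and Lemma \ref{L:geom}(b) applies to the positions of the $z^{(j)}$. The components of $\Xi$ along $x_2,\dots,x_N$ are therefore $-B\xi'$. Those along $v_2,\dots,v_N$ are $B\xi$ plus terms in $\xi'$. Those along $x_1$ and $v_1$ are $-a'$ and $a$ plus terms in $\xi,\xi'$. So $\Xi$ is block triangular, with blocks bounded by $M^p$, and $\|\Xi^{-1}\|\le M^p$. It follows that $W=\Sigma\,(D_\sigma\Psi\;\Sigma)^{-1}$ is well defined and satisfies
\begin{equation}\label{E:W}
D_\sigma\Psi\;W=I,\qquad\|W\|\le\eps^{-4},\qquad\|D_\sigma W\|\le\eps^{-6}.
\end{equation}

\emph{Step 3: overlap.} Let $|w|\le\eps^{10}$, and suppose that the segment from $z$ to $z+w$ lies in $\mathcal B_Q$. Along solutions of
\[
\frac{d\sigma}{du}=-\bigl(W\,D_z\Psi\bigr)(z+uw,\sigma)\,w,\qquad0\le u\le1,
\]
the point $\Psi(z+uw,\sigma)$ is constant. By \eqref{E:close} and \eqref{E:W}, the right side has size at most $2\eps^6$ and $\sigma$-derivative at most $3\eps^4$. Hence the time-one map $\sigma\mapsto\sigma'$ sends the ball of radius $(1-\eps)\eps^4$ injectively into the ball of radius $\eps^4$, with Jacobian at least $e^{-3n\eps^4}\ge\frac12$. The smaller ball has at least half the volume of the larger.

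Since $\Psi(z,\sigma)=\Psi(z+w,\sigma')$, we may compare both $h(z)$ and $h(z+w)$ with the value of $h$ at this point, and integrate over the smaller ball. We obtain
\begin{equation}\label{E:overlap}
|h(z+w)-h(z)|^2\le4F_Q(z)+8F_Q(z+w),
\end{equation}
where $F_Q(z)$ is the average of $|h(\Psi(z,\sigma))-h(z)|^2$ over $|\sigma|\le\eps^4$.

\emph{Step 4: summation over cubes.} Let $\mathcal C_Q$ be the part of $\mathcal B_Q$ where $\operatorname{dist}(x,\partial Q)\ge\eta/(8dN)$. By \eqref{E:close}, every $\Psi_i(\cdot,\sigma)$ maps $\mathcal C_Q$ into
\[
\hat Q=\{z:\ x_j\in Q_j\text{ for all }j\ge2\}.
\]
Write $h\circ\Psi-h$ as a telescoping sum and apply \eqref{E:move} to each term. The Cauchy--Schwarz inequality, \eqref{E:weight} and preservation of volume give
\[
\int_{\mathcal C_Q}F_Q\,d\gamma\le K^2M^p\sum_{k=0}^3\int_{\hat Q}g_{t_k}^2\,d\gamma .
\]
Although there are exponentially many cubes, a point belongs to at most $|\Lambda|\eta^{-d}\le M^p$ of the sets $\hat Q$.

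Call $x$ \emph{central} if it is at distance at least $\eta/(4dN)$ from the boundary of its cube $Q$. If $z\in\G^+$ and $x$ is central, then the segment from $z$ to $z+w$ lies in $\mathcal C_Q$, and the Gibbs densities at its ends differ by a factor at most $2$. Summing \eqref{E:overlap} over cubes, we find
\[
\int_{\G^+}\mathbf 1_{\{x\text{ central}\}}|h(z+w)-h(z)|^2\,d\gamma\le M^p\eps^{-3}\D(h).
\]
This holds for every translate of the grid. Under a uniformly random translation, a given $x$ is central with probability at least $\frac12$. Averaging over translations and absorbing $\eps^{-3}$ in $M^p$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:comp}]
Fix all particles other than $j$. Regard $h$ as a function of $\zeta=z_j$, and let $\pi(\zeta)\propto e^{-\beta(|v_j|^2/2+U_j)}$ be the conditional density. Let $\mathcal S\subset\mathcal S^+$ be the sections of $\G$ and $\G^+$. We may assume that $\mathcal S$ is not empty. Put $\delta=M^{-p_1}$, and partition $\Lambda\times\RR^d$ into equal cubic cells of diameter between $\delta/4$ and $\delta/2$. At most $M^p$ cells meet $\mathcal S^+$. Increasing $p_1$ if necessary, we may assume that $\delta<r/2$ and that $\pi$ varies by a factor at most $2$ on each of these cells.

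Join $\zeta,\zeta'\in\mathcal S$ by a curve as follows. First shrink the velocity linearly to zero. Then move the position, staying at distance at least $3r/2$ from the other particles, by Lemma \ref{L:geom}(c). Finally let the velocity grow linearly to its final value. The $\delta$-neighborhood of this curve lies in $\mathcal S^+$. By Lemma \ref{L:geom}(a), on this neighborhood $\pi\ge M^{-p}\min\{\pi(\zeta),\pi(\zeta')\}$. Integrating over a $\delta$-ball about a point of the curve with zero velocity shows that the normalizing constant of $\pi$ is at least $M^{-p}$. Hence $\pi\le M^p$ on $\mathcal S$, and
\begin{equation}\label{E:path}
\pi(\zeta)\pi(\zeta')\le M^p\pi(\xi)\qquad\text{for all $\xi$ within $\delta$ of the curve.}
\end{equation}

The curve gives a chain of touching cells $C_0\ni\zeta,\ C_1,\dots,C_k\ni\zeta'$ with $1\le k\le M^p$. For independent uniform points $\xi_i\in C_i$ we have $|\xi_i-\xi_{i-1}|\le\delta$ and
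$|h(\xi_k)-h(\xi_0)|^2\le k\sum_i|h(\xi_i)-h(\xi_{i-1})|^2$. Take expectations, use \eqref{E:path}, and sum over all pairs of cells that meet $\mathcal S$. This gives
\[
\iint_{\mathcal S\times\mathcal S}|h(\zeta)-h(\zeta')|^2\pi(\zeta)\pi(\zeta')\,d\zeta\, d\zeta'
\le M^p\int_{|w|\le\delta}\int_{\mathcal S^+}|h(\xi+w)-h(\xi)|^2\pi(\xi)\,d\xi\,dw,
\]
where now $w\in\RR^{2d}$. Integrate over the other particles and apply Lemma \ref{L:shift}.
\end{proof}

\section{Approach to Equilibrium in $L^2$}\label{S:L2}

\begin{thm}\label{T:gas}
For the gas there is $\alpha=\alpha(d,s)>0$ with the following property. At every density and temperature, for $N\ge N_0$, $t\ge N^{1/\alpha}$ and bounded $h_0$,
\begin{equation}\label{E:gas}
\frac1t\int_0^t\E(h_u)\,du\le2\,t^{-\alpha}\|h_0\|_\infty^2,\qquad\text{and}\qquad\Theta(t)^2\le2\,\Gamma_N^{-1}t^{-\alpha}.
\end{equation}
Under \eqref{E:dilute}, $\Theta(t)^2\le Ct^{-\alpha}$ for these $t$.
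\end{thm}

\begin{thm}\label{T:plasma}
For the plasma at any $\beta>0$ there is $\alpha>0$ such that $\Theta(t)\le e^{-t^\alpha}$ for $N\ge N_0$ and $t\ge N^{1/\alpha}$.
\end{thm}

The first inequality in \eqref{E:gas} needs no information about the phase of the system. Note that
\[
\|h-P_1\cdots P_Nh\|^2\le\sum_j\|(I-P_j)h\|^2\le\E(h).
\]
So even in a liquid or a solid, from a polynomially bounded initial density, one thermostat makes all $N$ velocities nearly Maxwellian and independent of the positions at most times in an interval of polynomial length.

We first relate $\D$ to the true dissipation. Put $\D_2(h)=\int_0^2\|(I-P_1)(h\circ\Phi_{-u})\|^2du$.

\begin{lem}\label{L:diss}
Solutions of \eqref{E:master} satisfy $\D_2(h_t)\le M^2\bigl(\|h_t\|^2-\|h_{t+2}\|^2\bigr)$.
\end{lem}

\begin{proof}
Take $t=0$. The flow acts unitarily and $0\le\T\le\mu N$, so
\[
\Delta:=\|h_0\|^2-\|h_2\|^2=2\int_0^2\langle h_u,\T h_u\rangle\,du .
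\]
Duhamel's formula gives $\|h_u-h_0\circ\Phi_{-u}\|^2\le2\int_0^2\|\T h_{u'}\|^2du'\le\mu N\Delta$ for $u\le2$. Also, $\int_0^2\|(I-P_1)h_u\|^2du\le\Delta/(2\mu)$. Hence $\D_2(h_0)\le(\mu^{-1}+4\mu N)\Delta$.
\end{proof}

It remains to deal with the complement of $\G$. For the gas we use its small measure.

\begin{lem}\label{L:bad}
For the gas, $\gamma(\G^c)\le CM^{-3}$.
\end{lem}

\begin{proof}
Choose $r_0$ so that a ball of radius $r_0$ has volume $1/(2\rho)$. Whatever the other particles do, the positions $x_j$ at distance at least $r_0$ from all of them fill at least half of $\Lambda$. The average of $U_j$ over these positions is at most $2\rho\int_{|x|\ge r_0}|V|$. By Jensen's inequality, $\int e^{-\beta U_j}dx_j\ge c|\Lambda|$. Thus $\gamma(U_j\ge u)\le Ce^{-\beta u}$ for every $u$.

Suppose the smallest distance $r_*$ in a configuration is less than $4r$, and let $j$ belong to a pair that attains it. At most $Cr_*^{-d}$ particles interact with $j$, and $V$ is bounded below. Therefore
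\[
U_j\ge\tfrac34r_*^{-s}-Cr_*^{-d}\ge\tfrac12(4r)^{-s}=4\beta^{-1}\log M .
\]
This has probability at most $CNM^{-4}$. Some speed exceeds $M$ with probability at most $CNe^{-cM^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gas}]
Proposition \ref{P:comp} and Lemma \ref{L:bad} give
\[
\E(h)\le M^p\D(h)+4N\gamma(\G^c)\|h\|_\infty^2\le M^p\D(h)+M^{-1}\|h\|_\infty^2 .
\]
Fix this $p$. By Lemma \ref{L:diss}, $\int_0^t\D(h_u)\,du\le2M^2\|h_0\|^2$. Taking $\alpha=1/(p+4)$ and $M=t^\alpha\ge N$ proves the first inequality. The second follows because $\|h_u\|$ is nonincreasing and $\Gamma_N\|h_u\|^2\le\E(h_u)$ when $h_0$ has mean zero. The last assertion follows from Lemma \ref{L:gap}.
\end{proof}

For the plasma we can say more: \emph{every} trajectory of moderate energy spends almost all its time in $\G$.

\begin{lem}\label{L:mor}
For the plasma, if $H(z)\le M^2/4$, then the set of $u\in[0,1]$ with $\Phi_uz\notin\G$ has measure at most $CM^{-5}$.
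\end{lem}

\begin{proof}
Since $U\ge-CN$, we have $|v|\le M$ along the trajectory. Let $\psi$ be an even function on $\Lambda$, smooth away from $0$ and equal to $|x|$ near $0$. On $\RR^2$, the function $\psi(x)+C|x|^2$ is convex for large $C$. Put
\[
\mathcal M=\sum_{i<k}\psi(x_i-x_k),\qquad n_i=\sum_{k\ne i}\nabla\psi(x_i-x_k),
\]
and let $\xi_{ij}$ be a shortest representative of $x_i-x_j$. Newton's equations give
\[
\ddot{\mathcal M}\ge-CN|v|^2-\frac1N\sum_{i<j}\nabla G(\xi_{ij})\cdot(n_i-n_j).
\]
In $\xi_{ij}\cdot(n_i-n_j)$, each $k\ne i,j$ contributes at least $-C|\xi_{ij}|^2$, by convexity. The pair itself contributes $2\xi_{ij}\cdot\nabla\psi(\xi_{ij})\ge2|\xi_{ij}|-C|\xi_{ij}|^2$. Since $-\nabla G(\xi)=\xi/|\xi|^2+O(1)$ and $|n_i|\le CN$, we get
\[
\ddot{\mathcal M}\ge\frac2N\sum_{i<j}\frac1{|\xi_{ij}|}-CM^3 .
\]
Also $|\dot{\mathcal M}|\le CM^3$. Hence $\int_0^1\sum_{i<j}|\xi_{ij}|^{-1}du\le CM^4$, and some distance is less than $4r$ during a time at most $CM^4r=CM^{-5}$.
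\end{proof}

\begin{proof}[Proof of Theorem \ref{T:plasma}]
The function $G$ is bounded below and has mean zero. By Jensen's inequality, the conditional density of one position given the others is therefore bounded by $C$. For the same reason $|\log Z(\beta)|\le CN$, and likewise at $\beta/2$. These facts give
\[
\sup_{z\in\G}\mathbb P(\bz^j\notin\G\mid\bz=z)\le CNr^2+Ce^{-cM^2}\le M^{-5},\qquad
\gamma(H>M^2/4)\le e^{CN-\beta M^2/8}.
\]
Let $h$ be bounded with mean zero. By exchangeability, the part of $\EE|h(\bz)-h(\bz^j)|^2$ omitted in Proposition \ref{P:comp} is at most $4\int_{\G^c}h^2d\gamma+4M^{-5}\|h\|^2$. Thus
\[
\Gamma_N\|h\|^2\le M^p\D(h)+2N\int_{\G^c}h^2\,d\gamma+2M^{-4}\|h\|^2 .
\]
Apply this to $h\circ\Phi_{-u}$ and average over $u\in[0,1]$. Lemma \ref{L:mor} and the invariance of $\gamma$ yield
\[
\Gamma_N\|h\|^2\le M^p\D_2(h)+CM^{-4}\|h\|^2+2N\gamma(H>M^2/4)\,\|h\|_\infty^2 .
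\]
By Lemma \ref{L:gap}, $\Gamma_N\ge1/(10M^2)$, so the middle term can be absorbed on the left. With Lemma \ref{L:diss} we obtain
\[
\|h_t\|^2\le M^p\bigl(\|h_t\|^2-\|h_{t+2}\|^2\bigr)+e^{-3M}\|h_0\|_\infty^2 .
\]
Fix this $p$. Iteration gives $\Theta(t)^2\le(1-M^{-p})^{\lfloor t/2\rfloor}+e^{-3M}$. For $\alpha=1/(p+2)$ and $M=t^\alpha$, the right side is at most $e^{-2M}$.
\end{proof}

\begin{xrem}
These proofs use only that $-\T$ is a self-adjoint Markov generator with $c(I-P_1)\le\T\le CN$. They therefore also cover the weak thermostat of \cite{BLV,TV}.
\end{xrem}

The slow exchange of energy, which is responsible for the rate $m/N$ in \cite{TV}, gives a lower bound here as well.

\begin{prop}\label{P:lower}
In both models, $\Theta(t)\ge c$ for $t\le cN/m$.
\end{prop}

\begin{proof}
Under $\gamma$, velocities are independent of positions, so
\[
\Bigl|\int e^{iH/\sqrt N}d\gamma\Bigr|\le\Bigl(1+\frac1{\beta^2N}\Bigr)^{-dN/4}\le1-c .
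\]
Hence $\cos(H/\sqrt N)$ or $\sin(H/\sqrt N)$ has variance at least $c$. Subtract its mean and call the result $h_0$. This function is invariant under the flow, is bounded by $2$, and satisfies $\langle h_0,\T h_0\rangle\le Cm/N$. The claim follows from
\[
\frac12\frac d{dt}\|h_t-h_0\|^2=-\langle h_t-h_0,\T h_t\rangle\le\frac14\langle h_0,\T h_0\rangle .\qedhere
\]
\end{proof}

\section{Approach to Equilibrium in Entropy}\label{S:ent}

Let $f_t$ be the solution of \eqref{E:master} starting from a probability density $f_0$ relative to $\gamma$.

\begin{thm}\label{T:entropy}
Let $1<q<\infty$ and $\vartheta=1-1/q$. In both models,
\begin{equation}\label{E:interp}
\|f_t-1\|_1\le3\,\Theta(t)^\vartheta\|f_0\|_q,\qquad S(f_t)\le\frac6\vartheta\,\Theta(t)^\vartheta\|f_0\|_q .
\end{equation}
For the plasma and $t\ge N^{1/\alpha}$, we also have
\begin{equation}\label{E:cold}
\|f_t-1\|_1\le5\,(1+S(f_0))\,t^{-\alpha}.
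\end{equation}
\end{thm}

For the plasma this covers states macroscopically far from equilibrium. A Gibbs state at any other temperature has $\|f_0\|_q\le e^{CN}$ for $q$ close to $1$, so its entropy falls below $e^{-N}$ by time $CN^{1/\alpha}$. Independent particles with any bounded, compactly supported one-particle density have $S(f_0)\le CN$. This includes such densities that are stable steady states of the Vlasov equation: one thermostat limits their lifetime to a power of $N$.

\begin{proof}
The linear map $h_0\mapsto h_t-\int h_0\,d\gamma$ has norm at most $2$ on $L^1$. From complex $L^\infty$ to $L^2$ it has norm at most $2\sqrt2\,\Theta(t)$. Let $1/\tilde q=1-\vartheta/2$. The Riesz--Thorin theorem gives $\|f_t-1\|_{\tilde q}\le3\,\Theta(t)^\vartheta\|f_0\|_q$. By Jensen's inequality,
\[
S(f_t)\le\frac{\tilde q}{\tilde q-1}\log\|f_t\|_{\tilde q}\le\frac2\vartheta\|f_t-1\|_{\tilde q}.
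\]
This proves \eqref{E:interp}.

For \eqref{E:cold}, note that the part of $f_0$ on $\{f_0>e^k\}$ has mass at most $(1+S(f_0))/k$. Applying Theorem \ref{T:plasma} to the other part gives
\[
\|f_t-1\|_1\le e^{k-t^\alpha}+2(1+S(f_0))/k .
\]
Take $k=t^\alpha/2$.
\end{proof}

For the gas, \eqref{E:interp} gives a polynomial time only when $\|f_0\|_q$ is polynomial in $N$. This is enough to change the temperature by a finite amount, provided the bath is adjusted gradually.

\begin{thm}\label{T:cool}
Suppose that the gas satisfies \eqref{E:dilute} at $\beta'$ and at $\beta''$, and put $\beta_k=\beta'+k(\beta''-\beta')/N$. Start from the Gibbs state at $\beta'$. For $k=1,\dots,N$ in turn, run the thermostat at inverse temperature $\beta_k$ for a time $t\ge N^{1/\alpha}$. Then the final $N$-particle law is within $CNt^{-\alpha/4}$ in total variation of the Gibbs state at $\beta''$.
\end{thm}

\begin{proof}
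Since $b_\beta$ is increasing and continuous, \eqref{E:dilute} holds on a neighborhood of the interval between $\beta'$ and $\beta''$. Inserting the particles one at a time gives
\[
(|\Lambda|-Nb_\beta)^N\le\int e^{-\beta U}dx\le|\Lambda|^N .
\]
So the convex function $\log(Z(\beta)/|\Lambda|^N)$ is $O(N)$ on that neighborhood, and has Lipschitz constant $O(N)$ near the interval. The density $f$ of the Gibbs state at $\beta_{k-1}$ relative to the one at $\beta_k$ therefore satisfies
\[
\|f\|_2^2=\frac{Z(2\beta_{k-1}-\beta_k)\,Z(\beta_k)}{Z(\beta_{k-1})^2}\le C .
\]
By \eqref{E:interp} with $q=2$ and Theorem \ref{T:gas}, stage $k$ brings the first of these states within $Ct^{-\alpha/4}$ of the second. Markov evolutions contract total variation, so the final error is at most the sum of these $N$ errors.
\end{proof}

\section{Conclusion}

The random collisions of the Kac model are not needed for one thermostat to equilibrate $N$ particles in polynomial time. For the plasma and the dilute repulsive gas, Newton's equations suffice, and the time at which $\Theta$ falls below a small constant lies between $cN/m$ and a fixed power of $N$.

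Three questions remain. First, our exponents are large, and we do not identify the true power of $N$. Second, for potentials with an attractive part we have not proved a polynomial lower bound on $\Gamma_N$, even at low density. For them, relaxation of the positions is reduced to that property of the Gibbs measure. Third, we do not treat a sudden macroscopic quench of the gas. This would require control of the rare configurations in which the thermostated particle is caged or other particles are shielded from it, and we have no analogue of Lemma \ref{L:mor} for those.

\appendix
\section{Appendix: Spectral Gap of the Heat-Bath Dynamics}

We use the standard device of squaring the generator to reduce to two particles; see \cite{Kna,Cap}. Low-density estimates of a similar kind appear in \cite{BCDP}.

\begin{lem}\label{L:gap}
For the gas under \eqref{E:dilute}, $\Gamma_N\ge c$. For the plasma, $\Gamma_N\ge1/(10N^2)$.
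\end{lem}

\begin{proof}
Let $D_j=I-E_j$ and $L=\sum_jD_j$. The kernel of $L$ consists of the constants. Condition on all particles except $i$ and $j$. The conditional law of $(z_i,z_j)$ is symmetric. Suppose that $\kappa,\kappa_+\in[0,1)$ satisfy, for every conditioning and every $u$ of conditional mean $0$ and variance $1$,
\[
|\EE\,u(z_i)u(z_j)|\le\kappa,\qquad \EE\,u(z_i)u(z_j)\le\kappa_+ .
\]
On functions of conditional mean zero, $E_i+E_j=JJ^*$, where $J(u,u')=u(z_i)+u'(z_j)$. We have $\|J\|^2\le1+\kappa$, so $D_i+D_j\ge1-\kappa$ on these functions. Hence $(D_i+D_j)^2\ge(1-\kappa)(D_i+D_j)$. Since $\sum_{i<j}(D_i+D_j)^2=L^2+(N-2)L$, summation gives
\begin{equation}\label{E:knabe}
L^2\ge\bigl(1-(N-1)\kappa\bigr)L .
\end{equation}
The map $J^*$ sends symmetric functions to pairs $(u,u)$. So on permutation-symmetric functions, \eqref{E:knabe} holds with $\kappa_+$ in place of $\kappa$.

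The conditional law is proportional to $(1-w(x_i-x_j))\,\nu(dz_i)\nu(dz_j)$. Here $w=1-e^{-\beta\phi}$, and $\nu$ is the Gibbs law of one particle in the field of the other $N-2$. Let $\mathcal W$ be the operator on $L^2(\nu)$ with kernel $w$, and let $\omega=\sup_x\int|w(x-x')|\,d\nu$, so that $\|\mathcal W\|\le\omega$. The condition of mean zero reads $\nu(u)=\langle u,\mathcal W1\rangle_\nu$, and
\begin{equation}\label{E:corr}
\frac{\EE\,u(z_i)u(z_j)}{\EE\,u(z_i)^2}=\frac{\langle u,\mathcal W1\rangle_\nu^2-\langle u,\mathcal Wu\rangle_\nu}{\langle u^2,1-\mathcal W1\rangle_\nu}.
\end{equation}
The absolute value of this ratio is at most $(\omega+\omega^2)/(1-\omega)$.

For the gas, $0\le w\le1$ and $\prod_k(1-w_k)\ge1-\sum_kw_k$. The position density of $\nu$ is therefore at most $(|\Lambda|-Nb_\beta)^{-1}$. Thus $N\omega\le\rho b_\beta/(1-\rho b_\beta)<1$, and \eqref{E:knabe} gives $\Gamma_N\ge c$.

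For the plasma, the position density of $\nu$ is bounded by $C$, and $w=\beta G/N+O(G^2/N^2)$. Hence $\omega\le C/N$. Since $G$ is positive semidefinite and square integrable, $\langle u,\mathcal Wu\rangle_\nu\ge-CN^{-2}\|u\|_\nu^2$. By \eqref{E:corr} we can take $\kappa=\frac12$ and $\kappa_+=C/N^2$. The gap on symmetric functions is then at least $\frac12$.

Finally, let $h$ have mean zero and let $h^s$ be its symmetrization. Then $\|h^s\|^2\le2\E(h^s)\le2\E(h)$. Let $E_{ij}$ be the conditional expectation given all particles but $i$ and $j$. The transposition $\tau_{ij}$ fixes $E_{ij}h$, so
\[
\|h-h\circ\tau_{ij}\|^2\le4\|h-E_{ij}h\|^2\le8\langle h,(D_i+D_j)h\rangle\le8\E(h).
\]
Every permutation is a product of at most $N$ transpositions, so $\|h-h^s\|^2\le8N^2\E(h)$. Altogether, $\|h\|^2\le10N^2\E(h)$.
\end{proof}

\end{document}
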